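\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\La}{\mathcal{L}_a}
\newcommand{\Ea}{\mathcal{E}_{a,\mathrm{rad}}}
\newcommand{\Qa}{Q_{a,\mathrm{rad}}}
\newcommand{\eps}{\varepsilon}
\let\Re\relax\DeclareMathOperator{\Re}{Re}
\let\Im\relax\DeclareMathOperator{\Im}{Im}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}

\begin{document}

\title[Soliton resolution with a strong inverse-square potential]{Soliton resolution below the two-soliton level for the radial cubic NLS with a strong inverse-square potential}
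\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study radial solutions of the three-dimensional focusing cubic Schr\"odinger equation with potential $a|x|^{-2}$ and large coupling $a$. We prove soliton resolution up to $4-o(1)$ times the mass-energy of the radial ground state: each solution blows up in finite time, scatters, or splits into a ground state and a linear wave. The constant $4$ is sharp. Up to any fixed multiple of the ground state level, we prove that global solutions are bounded in $H^1$ and that, for most times, they are close to a linear wave plus a sum of ground states.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behavior of radial solutions to
\begin{equation}\label{nls}\tag{$\mathrm{NLS}_a$}
(i\partial_t-\La)u=-|u|^2u,\qquad \La:=-\Delta+\tfrac{a}{|x|^2},\qquad (t,x)\in\R\times\R^3,
\end{equation}
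with $a>0$ and data in $H^1(\R^3)$. The flow conserves the mass and the energy,
\[
M(u)=\int_{\R^3}|u|^2\,dx,\qquad E_a(u)=\int_{\R^3}\tfrac12|\nabla u|^2+\tfrac{a}{2|x|^2}|u|^2-\tfrac14|u|^4\,dx,
\]
and their product is unchanged by the scaling symmetry $u\mapsto\lambda u(\lambda^2t,\lambda x)$.

The \emph{radial ground state} $\Qa$ is the non-negative solution of $\La Q+Q=Q^3$ that maximizes $\|f\|_{L^4}^4/(\|f\|_{L^2}\|\sqrt{\La}f\|_{L^2}^3)$ among radial functions. It was constructed by Killip, Murphy, Visan, and Zheng \cite{KMVZ} and is unique by \cite{BCMS}. We call every function $e^{i\theta}\lambda\Qa(\lambda x)$ a ground state, and we put
\[
\Ea:=M(\Qa)E_a(\Qa).
\]
Below this level there are only two kinds of behavior.

\begin{theorem}[Scattering/blowup dichotomy, {\cite[Theorem~1.6]{KMVZ}}]\label{T:KMVZ}
Let $a>0$ and let $u_0\in H^1(\R^3)$ be radial with $M(u_0)E_a(u_0)<\Ea$. The solution to \eqref{nls} with data $u_0$ scatters or blows up in finite time, according as $\|u_0\|_{L^2}\|\sqrt{\La}u_0\|_{L^2}$ is smaller or larger than the same quantity for $\Qa$.
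\end{theorem}

This extends the results of \cite{HR,DHR} for $a=0$. Solutions exactly at the threshold were classified in \cite{DR1} for $a=0$, in \cite{YZZ} for a range of negative $a$, and by Baker, Campos, Murphy, and Scarpelli \cite{BCMS} for radial data and $a>0$. For further results without symmetry, see \cite{MMZ,Yang}.

Threshold theorems are the first case of the soliton resolution conjecture, which predicts that a global solution of any size decouples into solitons and a linear wave. Much less is known above the threshold. For $a=0$, Nakanishi and Schlag \cite{NS} classified the radial solutions whose mass-energy exceeds that of the ground state by a sufficiently small amount. Nakanishi \cite{Nak} obtained a similar result at small mass for a potential with one bound state. At higher levels there are scattering and blowup criteria for special classes of data \cite{DR2}. There are also decompositions of a solution, assumed to be bounded in $H^1$, into a linear wave and a weakly localized remainder \cite{Tao1,Tao2,LS}, but they do not identify the remainder. In particular, none of these results excludes breathers, or global solutions with unbounded $H^1$ norm, at twice the ground state level.

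Our main result settles these questions on an interval of definite size, provided the potential is strong.

\begin{theorem}[Soliton resolution]\label{T:main}
For every $\Lambda<4$ there exists $a_0$ with the following property. Let $a\geq a_0$ and let $u$ be a radial $H^1$ solution to \eqref{nls} with $M(u)E_a(u)\leq\Lambda\Ea$. Then exactly one of the following occurs.
\begin{itemize}
\item[(i)] $u$ blows up in finite positive time.
\item[(ii)] $u$ is forward-global, and $\|u(t)-e^{-it\La}u_+\|_{H^1}\to0$ as $t\to\infty$ for some $u_+\in H^1$.
\item[(iii)] $u$ is forward-global, and there are $u_+\in H^1$, $\lambda>0$, and $\theta(t)\in\R$ such that
\[
\lim_{t\to\infty}\bigl\|u(t)-e^{i\theta(t)}\lambda\Qa(\lambda\,\cdot)-e^{-it\La}u_+\bigr\|_{H^1}=0.
\]
\end{itemize}
\end{theorem}

No a priori bound, spatial decay, or spectral property is assumed. The conclusion is false for every $\Lambda>4$, because there are sign-changing radial standing waves with mass-energy $(4+o(1))\Ea$ as $a\to\infty$; see Remark~\ref{R:sharp}. Beyond that level we prove the following.

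\begin{theorem}[Boundedness and approximate resolution]\label{T:all}
For all $\Lambda\geq1$ and $\eps>0$ there exists $a_0$ with the following property. Let $a\geq a_0$ and let $u$ be a forward-global radial $H^1$ solution to \eqref{nls} with $M(u)E_a(u)\leq\Lambda\Ea$. Then:
\begin{itemize}
\item[(i)] $\sup_{t\geq0}\|u(t)\|_{H^1}<\infty$.
\item[(ii)] There is $u_+\in H^1$ such that $\{u(t)-e^{-it\La}u_+\}_{t\geq0}$ is precompact in $H^1$.
\item[(iii)] For $t$ outside a set of upper density at most $\eps$, the function $u(t)-e^{-it\La}u_+$ lies within $L^2$ distance $\eps\|u\|_{L^2}$ of a sum of at most $\sqrt\Lambda$ ground states.
\end{itemize}
\end{theorem}

Both proofs use radial symmetry and the size of $a$ in an essential way. They give no explicit value of $a_0$, and they say nothing about $a=0$.

Let us describe the mechanism. When $a$ is large, the ground state is a thin spherical shell whose cross-section is the soliton of the one-dimensional cubic NLS. This picture is familiar for stationary problems \cite{AMN,PW,Miz}. In the units of Section~\ref{S:prelim}, a shell at rest with mass $m$ and radius $x$ has energy $mx^{-2}-\frac1{48}m^3x^{-4}$. It is in equilibrium when $m=2\sqrt6\,x$, and its energy is then $12/m$. Thus $d$ shells in equilibrium have mass-energy $(\sum m_i)(\sum12/m_i)\geq12d^2$. This explains the numbers $4$ and $\sqrt\Lambda$.

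The difficulty is to show that a solution that has stopped radiating consists of shells in equilibrium. Variational arguments cannot do this far above the threshold, and the limiting one-dimensional equation does have breathers. Our tool is a virial identity with three derivatives (Lemma~\ref{L:laws}). It is a weighted form of the conservation law that follows mass, momentum, and energy in the hierarchy of Zakharov and Shabat \cite{ZS}. The inhomogeneous terms that destroy this conservation law also distinguish a shell in equilibrium from a breather. The identity has no sign as it stands. However, as $a\to\infty$ its nonlinear terms converge to measures that are singular in space-time. Alberti's rank-one theorem \cite{Alberti,DPR} then forces all four densities to be transported with a common velocity. Under this constraint the identity becomes a sum of squares.

This gives rigidity up to errors that vanish as $a\to\infty$. Near a single shell, we use the same identity with a different weight and a modulated frequency to build an exact Lyapunov functional. That weight is modeled on the one in the generalized Pohozaev identity of \cite{SW}. The plan of deducing asymptotics from a Liouville theorem goes back to Martel and Merle \cite{MM}, and the use of virial estimates in place of dispersive estimates near a soliton is in the spirit of \cite{KMM}.

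Section~\ref{S:prelim} contains the reduction to one dimension and the virial identities. In Section~\ref{S:limit} we construct and estimate the limits of a global solution as $t\to\infty$. Section~\ref{S:lyap} contains the semiclassical argument, and Section~\ref{S:cc} the resulting decomposition into shells. Section~\ref{S:var} describes the ground state. The Liouville theorem is proved in Section~\ref{S:rigid}, and Theorems~\ref{T:main} and~\ref{T:all} in Section~\ref{S:proof}.

\section{Preliminaries}\label{S:prelim}

\subsection{Reduction to the half-line}
Put $h=a^{-1/2}$; we always assume that $h$ is small. For radial $u$ let $\psi(t,r)=hr\,u(t,r)$. From now on, $x$ and $s$ denote the slow variables
\[
x=hr,\qquad s=ht,\qtq{and} V:=x^{-2}=ar^{-2}.
\]
Radial $H^1(\R^3)$ becomes $H^1:=H^1_0(0,\infty)$, and \eqref{nls} becomes
\begin{equation}\label{eq}
i\psi_t+\psi_{rr}-V\psi+V|\psi|^2\psi=0,\qquad r>0,
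\end{equation}
with scaling symmetry $\psi\mapsto\psi(\lambda^2t,\lambda r)$. Spatial integrals are always taken with respect to $dr$. Weights $X$ are functions of $x$, and $X'=dX/dx$. We regard functions of $t$ as functions of $s$ without changing notation. A \emph{unit interval} is an interval of length one in $s$. We write
\[
m(f)=\int|f|^2,\quad \K(f)=\int|f_r|^2+V|f|^2,\quad \N(f)=\int V|f|^4,\quad e=\K-\tfrac12\N,
\]
so that $M(u)E_a(u)=8\pi^2a^2\,m(\psi)e(\psi)$. The functional $\N$ is weakly sequentially continuous on $H^1$, because radial $H^1(\R^3)$ embeds compactly in $L^4(\R^3)$.

If $A>0$ is a weight with $|A_r|\lesssim A$, then
\begin{equation}\label{GN}
\|f\|_{L^\infty}^2\leq2\|f\|_{L^2}\|f_r\|_{L^2},\qquad \int A|f|^6\lesssim m(f)^2\int A\bigl(|f_r|^2+|f|^2\bigr).
\end{equation}
For the second bound, estimate $\sup A|f|^4$ by the fundamental theorem of calculus.

\subsection{Local theory}
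By \cite[Theorem~2.15]{KMVZ}, data in $H^1$ give a unique solution in $C_tH^1$. The solution exists and is bounded on a time interval whose length depends only on the $H^1$ norm of the data. We call these solutions \emph{strong}.

\begin{lemma}[Weak continuity]\label{L:weak}
Fix $h$. Let $\psi_n$ and $\phi$ be strong solutions on a compact interval containing $t_0$, with $\psi_n(t_0)\rightharpoonup\phi(t_0)$ in $H^1$. Then $\psi_n(t)\rightharpoonup\phi(t)$ in $H^1$ for every $t$ in this interval.
\end{lemma}

\begin{proof}
On a short interval around $t_0$ the $\psi_n$ are bounded in $L^\infty_tH^1$. By the compact embedding, any weak limit solves the equation with data $\phi(t_0)$. Solutions of \eqref{nls} are unique in $L_t^\infty H^1$ by the $L_t^{8/3}L^4$ Strichartz estimate, so the limit is $\phi$. On this interval,
\[
\limsup_{n\to\infty}\K(\psi_n(t))\leq\sup_ne(\psi_n)+\tfrac12\sup_{t'}\N(\phi(t')).
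\]
The argument can therefore be iterated with a fixed step.
\end{proof}

\subsection{Virial identities}
Let $W=V(|\psi|^2-1)$ and $w=-i\psi_t=\psi_{rr}+W\psi$. We use the densities
\begin{gather*}
\rho=|\psi|^2,\quad j=\Im\bar\psi\psi_r,\quad K=|\psi_r|^2,\quad P=\Re\bar\psi w,\quad I=\Im\bar w\psi_r,\quad S=|w|^2,\\
N=V\rho^2,\quad Y=V\rho j,\quad J=Vj^2,\quad T=V\rho P,\quad U=V^2\rho^3,
\end{gather*}
and the combinations
\[
b=I+\tfrac12Y,\qquad \sigma=-2P-2V\rho+\tfrac32N,\qquad \Sigma=-2S-2VP+\tfrac32T+2J.
\]
We have
\begin{equation}\label{PJ}
P=\tfrac12\rho_{rr}-K-V\rho+N\qtq{and} J\leq U-T+\tfrac14V(\rho^2)_{rr}.
\end{equation}
The inequality follows on multiplying the identity by $V\rho$ and using $j^2\leq\rho K$.

\begin{lemma}[Balance laws]\label{L:laws}
Let $\psi$ solve \eqref{eq}, with $\partial_t^\alpha\partial_r^\beta\psi$ continuous in $r>0$ for $2\alpha+\beta\leq4$. Then, in the sense of distributions,
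\begin{align}
\rho_t+2j_r&=0,\label{law1}\\
j_t+(\sigma+\tfrac12\rho_{rr})_r&=\tfrac1r(2V\rho-N),\label{law2}\\
(K+V\rho-\tfrac12N)_t-2I_r&=0,\label{law3}\\
(b-\tfrac12j_{rr})_t+(\Sigma+\tfrac12P_{rr})_r&=\tfrac1r(2VP-T-4J).\label{law4}
\end{align}
\end{lemma}

\begin{proof}
The first three are the usual laws for mass, momentum, and energy; in \eqref{law2} we have eliminated $K$ by \eqref{PJ}. For \eqref{law4}, let $\gamma=\Re\bar w\psi_r$. Then
\[
j_r=\Im\bar\psi w,\qquad j_t=P_r-2\gamma,\qquad \rho\gamma=\tfrac12\rho_rP+jj_r.
\]
Together with \eqref{law1}, these give
\[
\tfrac12Y_t=-V(j^2)_r+\tfrac12V(\rho P_r-\rho_rP).
\]
Since $w_t=i(w_{rr}+Ww)+W_t\psi$, we have $I_t=-\Re\bar w_{rr}\psi_r-W\gamma+W_tj+\frac12S_r$. Here $W_tj=-V(j^2)_r$ and
\begin{align*}
\Re\bar w_{rr}\psi_r&=\gamma_{rr}-2(\Re\bar w\psi_{rr})_r+\Re\bar w\psi_{rrr}\\
&=\gamma_{rr}-2(S-WP)_r+\tfrac12S_r-W_rP-W\gamma.
\end{align*}
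Adding, we find
\[
b_t=-\gamma_{rr}+2(S-T+VP)_r-2V(j^2)_r+\tfrac12V(\rho P)_r+V_r(\rho-1)P.
\]
Substituting $\gamma=\frac12(P_r-j_t)$ and $V_r=-2V/r$ yields \eqref{law4}.
\end{proof}

For a weight $X$, define
\begin{gather*}
\A_X=\int Xj,\qquad \B_X=\int Xb-\tfrac12h^2X''j,\\
C_X=2\bigl(\tfrac Xx-X'\bigr)V+\tfrac12h^2X''',\qquad G_X=\tfrac32X'-\tfrac Xx.
\end{gather*}
In the absence of boundary terms, \eqref{law2} and \eqref{law4} give
\begin{align}
\tfrac{d}{ds}\A_X&=\int2X'K+2\tfrac XxV\rho-\tfrac12h^2X'''\rho-\bigl(\tfrac12X'+\tfrac Xx\bigr)N\label{A0}\\
&=\int-2X'P+C_X\rho+G_XN,\label{A}\\
\tfrac{d}{ds}\B_X&=\int-2X'S+C_XP+G_XT+2(XV)'j^2.\label{B}
\end{align}
Formula \eqref{A0} is the usual virial identity \cite[Section~2.4]{KMVZ}, and it holds for strong solutions with the bounded weights used below. For strong solutions of finite variance we may also take $X=x$:
\begin{equation}\label{virial}
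\tfrac{d}{ds}\int xj=2\K-\tfrac32\N=2e-\tfrac12\N=3e-\K.
\end{equation}

\section{Limit solutions}\label{S:limit}

Fix $e_0\geq1$. In Sections~\ref{S:limit}--\ref{S:rigid}, $\psi$ denotes a forward-global strong solution with
\begin{equation}\label{normal}
m(\psi)=1\qtq{and} e(\psi)\leq e_0.
\end{equation}
Unless stated otherwise, implicit constants depend on $e_0$ but not on $h$ or $\psi$. We do not yet know that $\psi$ is bounded in $H^1$. The argument of Ogawa and Tsutsumi \cite{OT} gives a bound on average.

\begin{lemma}[Averaged kinetic energy]\label{L:avg}
For all $s_0\geq1$, $\int_{s_0}^{s_0+1}\K(\psi)\,ds\lesssim1$.
\end{lemma}

\begin{proof}
Take $X\in C_c^\infty([0,\infty))$ with $0\leq X\leq x$, $X'\leq1$, and $X=x$ on $[0,1]$. By \eqref{GN}, $\int_{x>1}N\leq2\K^{1/2}$. Thus \eqref{A0} gives
\[
\tfrac{d}{ds}\A_X\leq3e-\K+C\K^{1/2}+C\leq C-\tfrac12\K.
\]
Now $2\A_X$ is the $s$-derivative of the bounded quantity $\int(\int_0^xX)\rho$. Multiply by a non-negative cutoff in $s$ and integrate by parts twice.
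\end{proof}

The next estimate uses an exterior Morawetz functional with a moving cutoff; compare \cite{LS}.

\begin{lemma}[Exterior decay]\label{L:ext}
For all $R_0\geq1$,
\[
\limsup_{s_0\to\infty}\int_{s_0}^{s_0+1}\int_{R_0\leq x\leq2R_0}(K+\rho)\,dr\,ds\lesssim R_0^{-95}.
\]
\end{lemma}

\begin{proof}
Let $R(s)\geq1$ be Lipschitz with $|\frac d{ds}R^2|\leq c$, where $c$ is a small absolute constant. Put
\[
X=\frac{x^{100}}{R^{100}+x^{100}}\cdot\frac{x}{1+x}\qtq{and}\M=\int X'K+Xx^{-3}\rho.
\]
We claim that
\begin{equation}\label{mor}
\tfrac d{ds}\A_X\geq\M-CR^{-100}(1+\K).
\end{equation}
Since $xX'+x^3|X'''|\lesssim X$, formula \eqref{A0} gives
\[
\tfrac d{ds}\A_X\geq(2-Ch^2)\M-\int|\partial_sX||j|-C\int Xx^{-3}\rho^2.
\]
Let $\tilde X=100X/[x(1+(x/R)^{100})]\leq X'$. Then $|\partial_sX|\leq cxR^{-2}\tilde X$ and $x^2R^{-4}\tilde X\lesssim Xx^{-3}$. By Cauchy--Schwarz, $\int|\partial_sX||j|\lesssim c\M$.

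Next, $X'\geq X/(x+x^2)$, so $Xx^{-3}\leq2X'/x_1$ for $x\geq x_1\geq1$. Hence
\[
\int_{x\geq x_1}Xx^{-3}\rho^2\leq\sup_{x\geq x_1}Xx^{-3}\rho\lesssim\int_{x\geq x_1}Xx^{-3}\bigl(|\psi||\psi_r|+h\rho\bigr)\lesssim(x_1^{-1/2}+h)\M.
\]
We fix $x_1$ large. The region $x\leq x_1$ contributes $O(R^{-100}\K^{1/2})$ by \eqref{GN}. This proves \eqref{mor}.

First take $R^2=cs/2$, for $s$ large. By Lemma~\ref{L:avg}, the error in \eqref{mor} is integrable and $|\A_X|\leq\K^{1/2}$ is bounded along a sequence $s\to\infty$. Therefore $\A_X$ has a finite limit as $s\to\infty$. Next take
\[
R^2=\min\{R_0^2+c|s-s_0|,\ cs/2\}.
\]
This agrees with the first choice at $s=s_0/2$ and at $s=2s_0$. Integrating \eqref{mor} between these times gives $\int_{s_0/2}^{2s_0}\M\,ds\leq CR_0^{-98}+o(1)$ as $s_0\to\infty$. For $|s-s_0|\leq1$ we have $R\sim R_0$, and so $\M\gtrsim R_0^{-3}\int_{R_0\leq x\leq2R_0}(K+\rho)$.
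\end{proof}

Fix $h$ and let $t_n\to\infty$. The functions $\psi(t_n+\cdot)$ are bounded in $L^\infty_tL^2$ and, locally in time, in $L^2_tH^1\cap L^6_{t,r}$. By the equation and the theorems of Arzel\`a--Ascoli and Aubin--Lions, a subsequence satisfies $\psi(t_n+t)\rightharpoonup\phi(t)$ in $L^2$ for every $t\in\R$, and converges strongly in $L^2_{\mathrm{loc}}(\R\times(0,\infty))$. The limit solves \eqref{eq} in the sense of distributions in $r>0$.

\begin{definition}[Limit solution]
Any $\phi$ obtained in this way is a \emph{limit solution} of $\psi$. A time $t_0$ is \emph{regular} for $\phi$ if $\liminf_n\K(\psi(t_n+t_0))<\infty$.
\end{definition}

Time translates of limit solutions are limit solutions. By Fatou's lemma, almost every time is regular. At a regular time, $e(\phi(t_0))\leq e(\psi)$. Moreover, by Lemma~\ref{L:weak}, $\phi$ coincides with the strong solution with data $\phi(t_0)$ throughout the lifespan of the latter. At this stage, $\phi$ could still be singular at $r=0$ on a null set of times.

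From now on all densities refer to $\phi$. We set
\[
k=\tfrac{17}3\qtq{and}\Theta(s)=\K(\phi)+\int(1+x)^{80}(K+\rho+\rho^3).
\]

\begin{proposition}[Estimates for limit solutions]\label{P:limit}
Let $\phi$ be a limit solution.
\begin{itemize}
\item[(i)] The derivatives $\partial_t^\alpha\partial_r^\beta\phi$ with $2\alpha+\beta\leq4$ are continuous in $r>0$. They are $O(r^{-30})$ as $r\to\infty$, locally uniformly in $t$, with constants depending on $h$.
\item[(ii)] On every unit interval, $\int\bigl[\Theta+\int x^{k-1}(S+J)\bigr]\,ds\lesssim1$.
\item[(iii)] Let $X$ be smooth in $x>0$ and a multiple of $x^k$ near $0$, with $X$ and its derivatives $O(x^k)$ at infinity. Then \eqref{A} and \eqref{B} hold as distributions in $s$. Also, \eqref{A} holds for $X=x^{k-2}$.
\item[(iv)] If $\zeta(x)$ is bounded and Lipschitz and $|s-s'|\leq1$, then
\[
\Bigl|\int\zeta\rho(s)-\int\zeta\rho(s')\Bigr|\lesssim\|\zeta'\|_{L^\infty}|s-s'|^{1/2}.
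\]
\end{itemize}
\end{proposition}

\begin{proof}
The bound on $\Theta$ in (ii) follows from Lemmas~\ref{L:avg} and~\ref{L:ext}, weak lower semicontinuity, summation over dyadic $R_0$, and \eqref{GN}.

For (i), we integrate the equation inward from $r=\infty$. Fix $r_0>0$ and $\eta\in C_c^\infty(\R)$; constants may depend on these and on $h$. The function $g=\eta(t)\phi$ solves
\[
g_{rr}+ig_t=f:=i\eta_t\phi+\eta V(1-\rho)\phi,
\]
and $r^{40}g$, $r^{40}g_r$, $r^{40}f$ belong to $L^2(\R\times(r_0/2,\infty))$. Taking the Fourier transform in $t$ gives $\hat g_{rr}-\tau\hat g=\hat f$. For almost every $|\tau|\geq1$ and all $r\geq r_0$,
\[
|\hat g(\tau,r)|\leq|\tau|^{-1/2}\int_{r/2}^\infty|\hat f(\tau,r')|\,dr'+e^{-|\tau|^{1/2}r/2}|\hat g(\tau,r/2)|.
\]
For $\tau<0$, this follows by integrating the first-order equations for $\hat g_r\pm i|\tau|^{1/2}\hat g$ from infinity. For $\tau>0$, subtract the particular solution on $(r/2,\infty)$ with kernel $-\frac1{2\sqrt\tau}e^{-\sqrt\tau|r-r'|}$; what remains is a multiple of $e^{-\sqrt\tau r}$. By Minkowski's inequality, for $\gamma\geq0$,
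\[
\|g(r)\|_{H_t^{\gamma+1/2}}\lesssim\int_{r/2}^\infty\|f(r')\|_{H^\gamma_t}\,dr'+\|g(r)\|_{L^2_t}+\|g(r/2)\|_{L^2_t}.
\]
Taking $\gamma=0$ gives $\|g(r)\|_{H_t^{1/2}}\lesssim r^{-39}$, for every $\eta$ and $r_0$. A product of three functions in $H^{1/2}(\R)$ lies in $H^{1/4}(\R)$, so next $\|g(r)\|_{H_t^{3/4}}\lesssim r^{-38}$. From here on the spaces are algebras, and each step gains half a derivative and loses one power of $r$. Thus $\|g(r)\|_{H_t^{15/4}}\lesssim r^{-32}$, which bounds three time derivatives pointwise. The equation and interpolation in $r$ now give (i).

By (i), we may use \eqref{B} with $X=(x-\eps)_+^k$, $\eps>0$. For this weight $X/x\leq X'$ and
\[
X'V^2+|X'''|^2/X'+|(X'V)''|\lesssim x^{k-5}\qtq{for}x>\eps.
\]
We use $|P|\leq(S\rho)^{1/2}$, $|T|\leq(SU)^{1/2}$, and $(XV)'j^2\leq X'J$. Together with \eqref{PJ} and $k>5$, these give, uniformly in $\eps$,
\begin{gather*}
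\int X'J\leq\int X'|T|+C\Theta,\qquad \tfrac d{ds}\B_X\leq-\int X'S+C\Theta,\\
|\B_X|\lesssim\Theta^{1/2}\Bigl(\int X'S\Bigr)^{1/2}+\Theta.
\end{gather*}
Multiply the differential inequality by the square of a cutoff in $s$, integrate by parts, absorb, and let $\eps\to0$. This proves (ii). Part (iii) follows from (i), (ii), and dominated convergence, using the weights $(x-\eps)_+^k$ and $(x-\eps)_+^{k-2}$.

If $\zeta$ vanishes near $0$, then (iv) follows from \eqref{law1} and $\int|j|\leq\K^{1/2}$. In general, cut $\zeta$ off at $x\sim\eps$. The extra flux is $O(\int_{x\sim\eps}K+V\rho)$, which tends to zero in $L^1_{\mathrm{loc}}(ds)$.
\end{proof}

\section{A Lyapunov functional in the semiclassical limit}\label{S:lyap}

A shell in equilibrium at radius $x$ has frequency $\frac12V(x)$. We therefore measure the distance from equilibrium by
\[
Z:=w-\tfrac12V\phi=\phi_{rr}-\tfrac32V\phi+V|\phi|^2\phi.
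\]

\begin{proposition}[Approximate rigidity]\label{P:Z}
Let $h_n\to0$ and let $\phi_n$ be limit solutions for $h=h_n$. Then
\[
\lim_{n\to\infty}\sup_{s_0\in\R}\int_{s_0}^{s_0+1}\int x^{k-1}|Z_n|^2\,dr\,ds=0.
\]
\end{proposition}

We use the rank-one theorem in the following form, due to De Philippis and Rindler.

\begin{lemma}[Rank-one theorem, {\cite[Corollary~1.13]{DPR}}]\label{L:rank}
Let $\mu$ be a $2\times2$ matrix of Radon measures on an open subset of $\R^2$. Suppose that the divergence of each row is a Radon measure. Then $d\mu/d|\mu|$ has rank at most one, almost everywhere with respect to the Lebesgue-singular part of $|\mu|$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{P:Z}]
By time translation it suffices to treat $s_0=0$, and we may pass to subsequences. We usually omit the index $n$. Define
\begin{equation}\label{defD}
\ell=b-\tfrac12Vj,\qquad F=\Sigma-\tfrac12V\sigma,\qquad \D=-\tfrac43|Z|^2-\tfrac83J+V\sigma+5F.
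\end{equation}

\textbf{Step 1: the identity.} Subtract \eqref{A} with weight $\frac12x^{k-2}$ from \eqref{B} with weight $x^k$. Apart from terms with a factor $h^2$, the integrand on the right is $x^{k-1}$ times
\[
kF+2VP-T-4J+V\sigma-V^2\rho+\tfrac12VN.
\]
This equals $\D$, as one sees by writing $k=5+\frac23$, expanding $\frac23F$, and using $|Z|^2=S-VP+\frac14V^2\rho$. The terms with a factor $h^2$ tend to zero by Proposition~\ref{P:limit}(ii). Thus, for any $\chi\in C_c^\infty(\R)$,
\begin{equation}\label{step1}
-\iint2\chi\chi_s\,x^k\ell\,dr\,ds=\iint\chi^2x^{k-1}\D\,dr\,ds+o(1).
\end{equation}
In Steps 2--4 we prove
\begin{equation}\label{sign}
\limsup_{n\to\infty}\iint\chi^2x^{k-1}\bigl(\D+\tfrac1{12}|Z|^2\bigr)\,dr\,ds\leq0.
\end{equation}

\textbf{Step 2: small and large radii.} Let $\zeta\in C_c^\infty(0,\infty)$ take values in $[0,1]$, equal $1$ on $[\eps,1/\eps]$, and satisfy $x|\zeta'|+x^2|\zeta''|\lesssim1$. Pointwise,
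\[
\D+\tfrac1{12}|Z|^2\leq-S+2(k-2)J+C\bigl(V|P|+|T|+V^2\rho+VN\bigr).
\]
Bounding $J$ by \eqref{PJ} and using Cauchy--Schwarz, we obtain
\[
\int(1-\zeta)x^{k-1}\bigl(\D+\tfrac1{12}|Z|^2\bigr)\leq C\int_{x\notin[\eps,1/\eps]}x^{k-5}(\rho+\rho^3)\lesssim\eps^{2/3}\Theta.
\]
So it suffices to prove \eqref{sign} with an additional factor $\zeta$.

\textbf{Step 3: the limit measures.} We view each density, multiplied by $dr\,ds$, as a measure in the variables $(s,x)\in\R\times(0,\infty)$. These measures are locally bounded by Proposition~\ref{P:limit}(ii). Along a subsequence they converge weakly to Radon measures, which we denote by the same letters. Since $\partial_r=h\partial_x$, \eqref{PJ} becomes
\begin{equation}\label{PJ2}
P=N-K-V\rho,\qquad \sigma=2K-\tfrac12N,\qquad 0\leq J\leq U-T.
\end{equation}
By Lemma~\ref{L:laws}, each of the pairs
\begin{equation}\label{pairs}
(\rho,2j),\qquad(j,\sigma),\qquad(\tfrac12N-P,-2I),\qquad(\ell,F)
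\end{equation}
has a Radon measure as its divergence in $(s,x)$.

We claim that $U$ is absolutely continuous with respect to $K$ and is carried by a Lebesgue-null set. By Proposition~\ref{P:limit}(iv), we may assume that the measures $\rho_n(s)\,dr$ converge vaguely, locally uniformly in $s$, to a vaguely continuous family $\rho^s$ of finite measures in $x$. Let
\[
\Omega=\{(s,x):\rho^s(\{x\})>0\}.
\]
This set is Borel, because $\rho^s(\{x\})$ is upper semicontinuous. Its time slices are countable, so it is Lebesgue-null.

Consider a compact rectangle $I_1\times I_2$ and let $\alpha=\sup_{s\in I_1}\rho^s(I_2)$. Let $\eta(s,x)$ be smooth and supported in the rectangle, with $0\leq\eta\leq1$. Apply $\|f\|_{L^6}^6\leq4\|f\|_{L^2}^4\|f_r\|_{L^2}^2$ to $f=\eta\phi_n$ and pass to the limit. This gives
\[
\int\eta^6x^4\,dU\leq4\alpha^2\int\eta^2\,dK,
\]
so $x^4U\leq4\alpha^2K$ in the interior of the rectangle. Every point outside $\Omega$ is interior to rectangles with arbitrarily small $\alpha$. The claim follows.

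\textbf{Step 4: the pointwise inequality.} Choose a positive Radon measure dominating all the limit measures, and now let the letters denote densities with respect to it. An inequality obtained by expanding a square with constant coefficients survives the weak limit. It therefore holds for the densities at almost every point, first for all rational coefficients and then for all real ones. In particular,
\[
P^2\leq\rho S,\qquad N^2\leq\rho U,\qquad T^2\leq SU.
\]
We continue to write $|Z|^2$ for $S-VP+\frac14V^2\rho$. We must show that $\D+\frac1{12}|Z|^2\leq0$ almost everywhere.

\emph{Points where $U=0$.} Here $N=T=J=0$, $P=-K-V\rho$, and $\sigma=2K$. The square $|w+V\phi|^2$ gives $S+VP\geq VK$, so $F=-2(S+VP)-VK\leq0$. The square $|Z+3V\phi|^2$ gives $|Z|^2\geq6VK=3V\sigma$. Hence $\D\leq-|Z|^2$.

\emph{Points where $U>0$.} Almost every such point lies in $\Omega$ and has $K>0$. It also has $\rho>0$, since otherwise $P=N=0$ and \eqref{PJ2} would give $K=0$. By homogeneity we may assume $\rho=1$. Put $p=j$. Apply Lemma~\ref{L:rank} to the first pair in \eqref{pairs} together with each of the other three. This yields
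\[
\sigma=2p^2,\qquad I=p(P-\tfrac12N),\qquad F=2p\ell.
\]
Writing $z=P-\frac12V$ and using \eqref{PJ2}, we get
\begin{gather*}
K=p^2+\tfrac14N,\qquad \tfrac34N=z+p^2+\tfrac32V,\\
I-\tfrac12Vj=pz-\tfrac12pN,\qquad F=2p^2z-p^2N+pY.
\end{gather*}
The squares $|Z-2ip\phi_r-(z+2p^2)\phi|^2$ and $V(j-\frac{15}{16}p\rho)^2$ now give
\[
|Z|^2\geq z^2+p^2N\qtq{and}\tfrac83J\geq5pY-\tfrac{75}{32}p^2N.
\]
Insert all this into \eqref{defD}, and use $\frac{125}{32}N\geq\frac{15}4N=5(z+p^2+\frac32V)$:
\begin{align*}
\D+\tfrac1{12}|Z|^2&\leq-\tfrac54z^2+10p^2z+2Vp^2-\tfrac{125}{32}p^2N\\
&\leq-\tfrac54(z-2p^2)^2-\tfrac{11}2Vp^2\leq0.
\end{align*}
This proves \eqref{sign}.

\textbf{Step 5: conclusion.} We return to $\phi=\phi_n$. We have $\ell=\Im\bar Z\phi_r+\frac12V\rho j$ and $j_r=\Im\bar\phi Z$. The function $\Gamma(r)=\int_0^rx^{k-2}\rho$ is at most $x^{k-2}$, so
\[
\Bigl|\int x^{k-2}\rho j\Bigr|=\Bigl|\int\Gamma j_r\Bigr|\leq\int x^{k-2}|\phi||Z|.
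\]
Hence $|\int x^k\ell|\lesssim\Theta^{1/2}(\int x^{k-1}|Z|^2)^{1/2}$. Take $\chi(s)=\chi_0(s/L)$, where $L\geq1$ and $\chi_0=1$ on $[-1,1]$, and put $y_n=\iint\chi^2x^{k-1}|Z_n|^2$. Since $\int\chi_s^2\Theta\,ds\lesssim L^{-1}$, \eqref{step1} and \eqref{sign} give
\[
y_n\leq CL^{-1/2}y_n^{1/2}+o(1).
\]
Thus $\limsup y_n\lesssim L^{-1}$, and $L$ is arbitrary.
\end{proof}

\section{Concentration compactness}\label{S:cc}

For $x_*>0$, let
\[
q_{x_*}(y)=\sqrt3\,\operatorname{sech}\bigl(\sqrt{3/2}\;y/x_*\bigr).
\]
Up to phase and translation, this is the only non-zero solution in $H^1(\R)$ of $x_*^2f''-\frac32f+|f|^2f=0$. Its mass is $m_*=2\sqrt6\,x_*$, and
\begin{equation}\label{values}
\int_\R(q_{x_*}')^2=\frac{12}{m_*},\qquad x_*^{-2}\int_\R q_{x_*}^2=\frac{24}{m_*},\qquad x_*^{-2}\int_\R q_{x_*}^4=\frac{48}{m_*}.
\end{equation}

Let $h_n\to0$ and let $\phi_n$ be limit solutions. We call a sequence of times $s_n$ \emph{good} if $s_n$ is regular for $\phi_n$, $\Theta_n(s_n)$ is bounded, and $\int x^{k-1}|Z_n(s_n)|^2\to0$. Propositions~\ref{P:limit} and~\ref{P:Z} and Chebyshev's inequality give the following.
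\begin{equation}\label{good}
\parbox{0.85\textwidth}{For any $\delta>0$ and any sequence of unit intervals, one can remove a set of measure at most $\delta$ from each interval so that every sequence chosen from the remaining sets is good.}
\end{equation}
We extend functions on $(0,\infty)$ by zero to $\R$.

\begin{lemma}[Decomposition into shells]\label{L:shells}
Let $s_n$ be good and $f_n=\phi_n(s_n)$. Along a subsequence, there are $d\geq0$, phases $\theta_i$, and points $\xi_n^i$ with $h_n\xi_n^i\to x_i\in(0,\infty)$ such that
\[
\Bigl\|f_n-\sum_{i=1}^de^{i\theta_i}q_{x_i}(\cdot-\xi_n^i)\Bigr\|_{L^2\cap L^\infty}\to0.
\]
With $m_i=2\sqrt6\,x_i$, we have
\[
m(f_n)\to\sum m_i,\qquad\N(f_n)\to\sum\frac{48}{m_i},\qquad\liminf e(f_n)\geq\sum\frac{12}{m_i}\geq12d^2.
\]
\end{lemma}

\begin{proof}
Apply the profile decomposition for bounded sequences in $H^1(\R)$ \cite[Proposition~3.1]{HK}. It writes $f_n$ as a sum of translated profiles, with mutually diverging centers $\xi_n^i$, plus a remainder. The profiles are the weak limits of $f_n(\cdot+\xi_n^i)$. The remainder becomes small in $L^4$, hence in $L^\infty$, as the number of profiles grows.

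As $\Theta_n(s_n)$ is bounded, the mass of $f_n$ outside $\eps\leq x\leq1/\eps$ is $O(\eps^2)$. So for each non-zero profile we may assume $h_n\xi_n^i\to x_i\in(0,\infty)$. Since $Z_n(s_n)\to0$ in $L^2$ on compact sets of $x$, the profile is $e^{i\theta_i}q_{x_i}$ after a translation. By lower semicontinuity, $\sum m_i\leq1$ and $\sum36/m_i\leq\liminf\K(f_n)$. Thus there are only finitely many profiles, and the remainder $v_n$ left by all of them tends to zero in $L^\infty$.

Pair $Z_n(s_n)$ with $\zeta(x)v_n$, where $0\leq\zeta\in C_c^\infty(0,\infty)$. The cubic term tends to zero because $\|v_n\|_{L^\infty}\to0$. The cross terms with the profiles tend to zero because $v_n(\cdot+\xi_n^i)\rightharpoonup0$. Hence $\int\zeta(|\partial_rv_n|^2+\frac32V|v_n|^2)\to0$. With the tightness of the mass, this gives $v_n\to0$ in $L^2$.

If $\eps$ is smaller than every $x_i$, then $\int_{x<\eps}V|f_n|^4\leq\K(f_n)\sup_{x<\eps}|f_n|^2\to0$. The remaining claims follow from \eqref{values}, $\sum m_i\leq1$, and Cauchy--Schwarz.
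\end{proof}

\begin{proposition}[Limit solutions are bounded]\label{P:strong}
If $h$ is small depending on $e_0$, then every limit solution is a strong solution on all of $\R$, and $\sup_s\bigl(\K(\phi)+\int x^8\rho\bigr)\lesssim1$.
\end{proposition}

\begin{proof}
It suffices to prove this for large $n$ along an arbitrary sequence $h_n\to0$. In Lemma~\ref{L:shells} we have $12/m_i\leq e_0$, so $x_i\geq\sqrt6/e_0$. Hence the mass in $x<2/e_0$ tends to zero along every good sequence. By \eqref{good} and Proposition~\ref{P:limit}(iv),
\[
\eta_n:=\sup_{s\in\R}\int_{x<1/e_0}\rho_n\to0.
\]
Take a good sequence $s_n$, and consider the strong solution with data $\phi_n(s_n)$. It agrees with $\phi_n$ on its lifespan. Splitting $\N$ at $x=1/e_0$ and arguing as for \eqref{GN}, we get
\[
\K=e+\tfrac12\N\leq e_0+\eta_n^{1/2}\K^{3/2}+e_0^2\K^{1/2}.
\]
So $4\eta_n\K\leq1$ implies $\K\leq8e_0^4$. For large $n$ the first inequality holds at $s_n$, and then by continuity $\K\leq8e_0^4$ on the whole lifespan. The lifespan is therefore $\R$. Finally, $\int x^8\rho$ and its $s$-derivative are both $O(\Theta)$, so $\int x^8\rho$ is bounded.
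\end{proof}

\section{Variational analysis}\label{S:var}

In the variables of \eqref{eq}, a non-negative ground state $Q$ solves $Q_{rr}=(V+\omega)Q-VQ^3$ for some $\omega>0$, and it minimizes $m\K^3/\N^2$. By \eqref{virial}, every $H^1$ solution of this equation satisfies
\begin{equation}\label{poho}
\omega m=e=\tfrac13\K=\tfrac14\N.
\end{equation}

\begin{proposition}[The ground state is a shell]\label{P:Q}
We have $m(Q)e(Q)\to12$ as $h\to0$; that is, $\Ea=(96\pi^2+o(1))a^2$. Every sequence $h\to0$ has a subsequence along which the non-negative ground states can be labeled $Q_\xi(r)=Q_1(r/\xi)$, $\xi>0$, with frequencies $\omega_\xi=\omega_1\xi^{-2}$, so that the following hold.
\begin{itemize}
\item[(i)] If $h\xi\to x_*>0$, then $Q_\xi(\cdot+\xi)\to q_{x_*}$ in $L^2\cap L^\infty$.
\item[(ii)] If $h\xi\to1$, then $\omega_\xi\to\frac12$, the convergence also holds in $C^2_{\mathrm{loc}}$, and
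\begin{equation}\label{decay}
Q_\xi+|\partial_rQ_\xi|+|\partial_r^2Q_\xi|\lesssim x^8e^{-|r-\xi|/4}.
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{poho}, the minimum of $m\K^3/\N^2$ is $\frac{27}{16}m(Q)e(Q)$. Testing with a truncation of $q_1(r-h^{-1})$ and using \eqref{values}, we get $m(Q)e(Q)\leq12+o(1)$. Normalize $m(Q)=1$. Then $e^{i\omega t}Q$ satisfies \eqref{normal} with $e_0=13$ and is its own limit solution. Lemma~\ref{L:shells} applies. We must have $d=1$, since the mass is one and $12d^2\leq13$. Thus $e(Q)\to12$ and $Q(\cdot+\xi^1)\to q_{x_1}$, where $h\xi^1\to x_1$. Setting $Q_\xi(r)=Q(r\xi^1/\xi)$ gives (i).

If $h\xi\to1$, then $\omega_\xi=e/m\to\frac12$, and the equation gives convergence in $C^2_{\mathrm{loc}}$. By (i), there is a fixed $L$ such that $\partial_r^2Q_\xi\geq(\frac12V+\frac14)Q_\xi$ for $|r-\xi|\geq L$. In this region, $B=x^{10}e^{-|r-\xi|/3}$ satisfies
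\[
B_{rr}\leq(200r^{-2}+\tfrac29)B\leq(\tfrac12V+\tfrac14)B.
\]
The maximum principle gives $Q_\xi\lesssim B$. The equation then bounds $\partial_r^2Q_\xi$, and integration from $0$ or from $\infty$ bounds $\partial_rQ_\xi$.
\end{proof}

\begin{remark}[Sharpness of the constant $4$]\label{R:sharp}
Fix $\omega=\frac12$ and let $\mathcal S(f)=(\K+\omega m)^2/(4\N)$. The minimum of $\mathcal S$ is attained at the ground state with this frequency, and it tends to $\sqrt6$. Minimize $\mathcal S(f^+)+\mathcal S(f^-)$ over real $f\in H^1$ with $f^\pm\neq0$. Since $\N$ is weakly continuous, the standard nodal Nehari argument (see \cite{BWW}) shows that the minimum is attained at a sign-changing solution $f$ of the stationary equation, and that it equals $\frac14\N(f)$. Test with two disjointly supported truncations of $q_1$, of opposite signs and centered at $h^{-1}\pm h^{-1/2}$. This shows that the minimum tends to $2\sqrt6$. By \eqref{poho}, $m(f)e(f)\to48$. The standing wave $e^{i\omega t}f$ satisfies none of the alternatives in Theorem~\ref{T:main}.
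\end{remark}

\section{Rigidity of limit solutions}\label{S:rigid}

\begin{theorem}[Liouville theorem]\label{T:rigid}
Let $e_0<48$. If $h$ is small depending on $e_0$, then every limit solution is either zero or a ground state at every time.
\end{theorem}

Suppose not. Then there are $h_n\to0$ and limit solutions $\phi_n$ of neither kind. By Proposition~\ref{P:strong} they are strong and uniformly bounded. We write $q=q_1$ and $m_q=2\sqrt6$.

\begin{lemma}[A single shell]\label{L:single}
After passing to a subsequence and rescaling by a fixed factor, the following holds. For any times $s_n$ there are $\theta_n$ and $\xi_n$, with $h_n\xi_n\to1$, such that $\|\phi_n(s_n)-e^{i\theta_n}q(\cdot-\xi_n)\|_{L^2}\to0$.
\end{lemma}

\begin{proof}
We may assume $m(\phi_n)\to m_*$. By Proposition~\ref{P:strong}, $\int xj$ is bounded in time. If $m_*=0$, then $\N\leq\|\phi_n\|_{L^\infty}^2\K\leq\frac12\K$ for large $n$. Then \eqref{virial} gives $\frac d{ds}\int xj\geq\K\geq e(\phi_n)>0$, which is impossible. So $m_*>0$.

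Since $e_0<48$, Lemma~\ref{L:shells} gives $d=1$ and $m_1=m_*$ for every good sequence. We rescale so that $m_*=m_q$; the earlier estimates persist, with constants depending on $m_*$. Along every good sequence, $\N\to48/m_q$ and the mass concentrates at $x=1$. By \eqref{virial}, $e(\phi_n)$ is the long-time average of $\frac14\N$. As $\N$ is uniformly bounded, \eqref{good} implies
\[
e(\phi_n)\to12/m_q=\tfrac12m_q.
\]

Now let $s_n$ be arbitrary and $f_n=\phi_n(s_n)$. By \eqref{good} and Proposition~\ref{P:limit}(iv), the mass of $f_n$ also concentrates at $x=1$. As $\K$ is bounded, $f_n\to0$ uniformly away from $x=1$. Hence $\N(f_n)=\int|f_n|^4+o(1)$ and $\int V|f_n|^2\geq m_q-o(1)$. It follows that
\[
\limsup_{n\to\infty}\int|\partial_rf_n|^2-\tfrac12|f_n|^4\leq-\tfrac12m_q=\int_\R(q')^2-\tfrac12q^4.
\]
So $f_n$ is a minimizing sequence for the energy of the one-dimensional cubic NLS at mass $m_q$. Such sequences converge to $q$ in $H^1(\R)$ up to phase and translation \cite{CL}.
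\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:rigid}]
We omit the index $n$. The symbol $o(1)$ refers to $n\to\infty$, uniformly in time.

\textbf{Step 1: modulation.} We write
\[
\phi=e^{i\theta(t)}(Q+f),\qquad Q=Q_{\xi(t)},\qquad\omega=\omega_{\xi(t)},\qquad y=r-\xi(t),
\]
with $\theta$ and $\xi$ chosen so that
\begin{equation}\label{orth}
\Im\int fQ=\Re\int f\,yQ=0.
\end{equation}
We have $\partial_\xi Q=-\frac r\xi Q_r$, so $\int Q^2\to m_q$ and $\int yQ\,\partial_\xi Q\to\frac12m_q$. By Lemma~\ref{L:single}, Proposition~\ref{P:Q}, and the implicit function theorem, $\theta$ and $\xi$ exist and are $C^1$, with $h\xi\to1$ and $\|f\|_{L^2}\to0$. Interpolation with Proposition~\ref{P:strong} gives
\begin{equation}\label{small}
\|f\|_{L^\infty}+\|(1+x)f\|_{L^2}=o(1).
\end{equation}
Put $\mu=V+\omega$ and $z=e^{-i\theta}(w-\omega\phi)$. Then $z=z_0+z_1+z_2$, where
\[
z_0=f_{rr}-\mu f,\qquad z_1=VQ^2(2f+\bar f),\qquad |z_2|\leq o(1)V|f|.
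\]
With a dot denoting $d/dt$, and with $\vartheta=\dot\theta-\omega$, the equation reads
\begin{equation}\label{feq}
f_t+i\vartheta(Q+f)+\dot\xi\,\partial_\xi Q=iz.
\end{equation}

Fix a smooth weight $X$ with $X'>0$ on $(0,\infty)$. We take it to be a multiple of $x^k$ near $0$ and a multiple of $x$ near $\infty$, with
\[
X(1)=\tfrac32,\qquad X'(1)=1.
\]
Thus $X$ agrees with $\frac32x^{2/3}$ to first order at $x=1$. We have $xX'\sim X$, $G_X(1)=0$, and $(XV)'(1)<0$. Define
\begin{align*}
\|f\|_*^2&=2\int X'|f_{rr}|^2+\bigl(X'\mu+\tfrac XxV\bigr)|f_r|^2+\tfrac XxV\mu|f|^2\\
&\sim\int X'\bigl(|f_{rr}|^2+\mu|f_r|^2+\mu V|f|^2\bigr).
\end{align*}
This is locally integrable in time, by Proposition~\ref{P:limit}(ii). Differentiating \eqref{orth} and using \eqref{decay} and \eqref{feq}, we obtain
\begin{equation}\label{mod}
|\vartheta|+|\dot\xi|\lesssim\|f\|_*,\qquad\dot\xi=-\frac2{m_q}\Im\int z\,yQ+o(\|f\|_*).
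\end{equation}
Moreover, $j=\Im(Qf_r-Q_rf+\bar ff_r)$ and $X\lesssim(1+x)\sqrt{X'}$. So \eqref{small} gives
\begin{equation}\label{AX}
\A_X=\Im\int X(Qf_r-Q_rf)+o(\|f\|_*).
\end{equation}

\textbf{Step 2: the functional.} Let $G=G_X$ and
\[
g=C_X-2\omega X'=2\tfrac XxV-2X'\mu+\tfrac12h^2X''',\qquad\Phi=(g+GVQ^2)Q.
\]
By \eqref{A} and \eqref{B},
\begin{align*}
\tfrac d{ds}\B_X-\omega\tfrac d{ds}\A_X={}&-2\int X'|z|^2+2\int(XV)'j^2\\
&+\Re\int\bar z\bigl(g+GV|Q+f|^2\bigr)(Q+f).
\end{align*}
The only part of first order in $f$ comes from $\Re\int z\Phi$. To remove it, we define
\[
\mathcal H=\B_X-\omega\A_X-h\Im\int f\Phi.
\]
Identity \eqref{A} for the standing wave $e^{i\omega t}Q$ says that $\int Q\Phi=0$. Hence, by \eqref{feq},
\[
\tfrac d{ds}\Bigl(h\Im\int f\Phi\Bigr)=\Re\int z\Phi-\vartheta\Re\int f\Phi+\dot\xi\Im\int f\,\partial_\xi\Phi.
\]
The functions $g$ and $G$ are $o(1)$ for bounded $y$, and everywhere $|g|\lesssim X'\mu$ and $|G|\lesssim X'$. Also $\partial_\xi\omega=O(h)$. By \eqref{decay} and \eqref{mod}, the last two terms above are therefore $o(\|f\|_*^2)$.

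The following contributions to $\frac d{ds}\mathcal H$ are also at most $o(\|f\|_*^2)$. In each case we use $|z|\lesssim|f_{rr}|+\mu|f|$.
\begin{itemize}
\item The term $\Re\int\bar z\,GV(|Q+f|^2(Q+f)-Q^3)$, since $|G|(Q^2+|f|^2)\leq o(1)X'$.
\item The term $2\int(XV)'j^2$. Its integrand is non-positive near $x=1$. Elsewhere $|(XV)'|\lesssim X'V$ and $j^2\leq o(1)(|f_r|^2+|f|^2)$.
\item The term $\Re\int g\bar z_1f$, and all terms of $-2\int X'|z|^2+\Re\int g\bar zf$ that contain $z_2$.
\end{itemize}
For the terms containing only $z_0$, integration by parts gives
\begin{align*}
-2&\int X'|z_0|^2+\Re\int g\bar z_0f\\
&=-2\int X'|f_{rr}|^2+\Re\int(4X'\mu+g)\bar ff_{rr}-\int(2X'\mu+g)\mu|f|^2\\
&=-(1+O(h^2))\|f\|_*^2.
\end{align*}
Finally, $\frac{d\omega}{ds}=-\frac{2\omega}{h\xi}\dot\xi=-(1+o(1))\dot\xi$. Altogether, for almost every $s$,
\begin{equation}\label{dH}
\tfrac d{ds}\mathcal H\leq-\|f\|_*^2-2\int X'\bigl(2\Re\bar z_0z_1+|z_1|^2\bigr)+\dot\xi\,\A_X+o(\|f\|_*^2).
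\end{equation}

\textbf{Step 3: coercivity.} We claim that there is $c>0$ such that, for large $n$ and almost every $s$,
\begin{equation}\label{coercive}
\tfrac d{ds}\mathcal H\leq-c\|f\|_*^2.
\end{equation}
If not, there are times, along a subsequence of $n$, at which $0<\|f\|_*<\infty$ and the right side of \eqref{dH}, divided by $\|f\|_*^2$, has non-negative lower limit. We may assume that $f(\cdot+\xi)/\|f\|_*$ converges weakly in $H^2_{\mathrm{loc}}(\R)$ to some $f_\infty=f_1+if_2$. By lower semicontinuity and \eqref{orth}, $f_\infty\in H^2(\R)$ and
\[
\beta:=2\|f_\infty''-\tfrac32f_\infty\|_{L^2}^2\leq1,\qquad\int_\R f_1\,yq=\int_\R f_2\,q=0.
\]
The corresponding limit of $z/\|f\|_*$ is $z_\infty=-L_+f_1-iL_-f_2$, where
\[
L_+=-\partial_y^2+\tfrac32-3q^2,\qquad L_-=-\partial_y^2+\tfrac32-q^2.
\]
By \eqref{decay}, $\sqrt{X'}z_1/\|f\|_*$ converges strongly, even with a polynomial weight in $y$. So the second term on the right of \eqref{dH}, divided by $\|f\|_*^2$, tends to $\beta-2\|z_\infty\|_{L^2}^2$.

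Since $L_-(yq)=-2q'$, we may define
\[
\Pi:=\int_\R yq\,L_-f_2=\int_\R qf_2'-q'f_2.
\]
By \eqref{mod} and \eqref{AX}, $\dot\xi/\|f\|_*\to2\Pi/m_q$ and $\A_X/\|f\|_*\to\frac32\Pi$. From $\int_\R y^2\operatorname{sech}^2y\,dy=\frac{\pi^2}6$ we compute $\|yq\|_{L^2}^2=\frac{\pi^2}{18}m_q$. Hence $3\Pi^2/m_q\leq\frac{\pi^2}6\|z_\infty\|_{L^2}^2$, and we arrive at
\[
0\leq-1+\beta-\bigl(2-\tfrac{\pi^2}6\bigr)\|z_\infty\|_{L^2}^2.
\]
As $\pi^2<12$, this forces $\beta=1$ and $z_\infty=0$. But $\ker L_+$ is spanned by $q'$ and $\ker L_-$ by $q$ \cite{Weinstein}. The orthogonality conditions then give $f_\infty=0$, contradicting $\beta=1$. This proves \eqref{coercive}.

\textbf{Step 4: conclusion.} We have $b=\Im\bar\phi_{rr}\phi_r+V(\frac32\rho-1)j$. Since $Q$ is real, every term of $\mathcal H$ contains a factor of $f$ or of one of its derivatives. Cauchy--Schwarz gives $|\mathcal H|\lesssim(1+\Theta^{1/2})\|f\|_*$. Multiply \eqref{coercive} by $\chi^2$, where $\chi=\chi_0(s/L)$ is as in Section~\ref{S:lyap}, and integrate by parts:
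\[
\int\chi^2\|f\|_*^2\,ds\lesssim L^{-1/2}\Bigl(\int\chi^2\|f\|_*^2\,ds\Bigr)^{1/2}.
\]
Letting $L\to\infty$ with $n$ fixed and large, we get $f\equiv0$. Thus $\phi_n$ is a ground state at every time, contrary to its choice.
\end{proof}

\section{Proof of Theorems~\ref{T:main} and~\ref{T:all}}\label{S:proof}

It remains to pass from weak limits to convergence in norm. We adapt Tao's double Duhamel argument \cite{Tao2}. The potential supplies the fast local decay that in \cite{Tao2} comes from high dimension. In the next proposition $a$ is fixed, and constants depend on $a$ and $\psi$. Let $H=-\partial_r^2+V$.

\begin{proposition}[Asymptotic compactness]\label{P:compact}
Let $a\geq2$ and let $\psi$ be a strong solution that is bounded in $H^1$ for $t\geq0$. Then there is $\psi_+\in H^1$ such that $v(t)=\psi(t)-e^{-itH}\psi_+$ has precompact range in $H^1$ for $t\geq0$.
\end{proposition}

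\begin{proof}
Let $\nu=\sqrt{a+1/4}\geq\frac32$ and $A=\partial_r-(\nu+\frac12)/r$. Then $H=A^*A$, and $\tilde H=AA^*$ is the same operator with $\nu+1$ in place of $\nu$. We have $Ae^{-itH}=e^{-it\tilde H}A$. We use the inner product $\langle f,g\rangle=\int f\bar g+Af\,\overline{Ag}$ on $H^1$, which $e^{-itH}$ preserves.

The operator $H$ is diagonalized by the Hankel transform, whose kernel $\sqrt{\kappa r}J_\nu(\kappa r)$ is bounded. The kernel of $e^{-itH}$ has modulus
\[
\frac{\sqrt{rr'}}{2|t|}\Bigl|J_\nu\Bigl(\frac{rr'}{2|t|}\Bigr)\Bigr|\lesssim|t|^{-5/2}(rr')^2.
\]
The same holds for $\tilde H$. Thus
\begin{equation}\label{disp}
|\langle e^{-itH}f,g\rangle|\lesssim|t|^{-5/2}[f][g],\qquad[f]:=\|r^2f\|_{L^1}+\|r^2Af\|_{L^1}.
\end{equation}
In particular, linear waves tend weakly to zero. The nonlinearity $\F=V|\psi|^2\psi$ satisfies $[\F(t)]\lesssim1$. By \eqref{disp} and Duhamel's formula, $e^{itH}\psi(t)$ has a weak limit $\psi_+$ in $H^1$ as $t\to\infty$. For $t>L\geq1$,
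\[
v(t)=\alpha^+(t)+\beta^+(t)=\alpha^-(t)+\beta^-(t)+e^{-itH}(\psi(0)-\psi_+).
\]
Here $\alpha^+$ and $\beta^+$ are the integrals of $-ie^{-i(t-t')H}\F(t')$ over $[t,t+L]$ and, weakly, over $[t+L,\infty)$. Likewise, $\alpha^-$ and $\beta^-$ are the integrals of $ie^{-i(t-t')H}\F(t')$ over $[t-L,t]$ and $[0,t-L]$. By \eqref{disp},
\begin{equation}\label{far}
|\langle\beta^+(t_1),\beta^-(t_2)\rangle|\lesssim L^{-1/2}\qtq{for all}t_1,t_2>L.
\end{equation}
Also, $e^{itH}\beta^+(t)\rightharpoonup0$ as $t\to\infty$.

We claim that $\alpha^\pm$ have precompact range for fixed $L$. By the Strichartz bounds of \cite[Remark~2.16]{KMVZ} and Sobolev embedding, the corresponding solution $u$ of \eqref{nls} is bounded in $L_t^{8/3}L^\infty$, uniformly over time intervals of length $L$. So $\F$ and $A\F$ are uniformly bounded in $L_t^{4/3}L^2$ on such intervals. Their $L^2$ norms over $r>R$ are $O(R^{-2})$. By duality, it suffices to show that if $g_n\rightharpoonup0$ in $L^2$, then $e^{-itH}g_n$ and $e^{-it\tilde H}g_n$ tend to zero in $L^4([-L,L];L^2(0,R))$.

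Split $g_n$ at Hankel frequency $\kappa_0$. The evolution of the low-frequency part tends to zero pointwise and boundedly. By Plancherel's theorem in $t$, the evolution of the high-frequency part is $O(\kappa_0^{-1/2})$ in $L^\infty_rL^2_t$. This gives convergence in $L^2([-L,L]\times(0,R))$. Interpolation with the $L_t^\infty L^2$ bound proves the claim.

Now suppose $t_n\to\infty$ and $v(t_n)\rightharpoonup v_\infty$. Along a subsequence, $\alpha^\pm(t_n)$ converge strongly and $\beta^\pm(t_n)\rightharpoonup\beta_\infty^\pm$. Pairing the two representations of $v(t_n)-v_\infty$ gives
\[
\langle v(t_n)-v_\infty,v(t_n)-v_\infty\rangle=\langle\beta^+(t_n),\beta^-(t_n)\rangle-\langle\beta^+_\infty,\beta^-_\infty\rangle+o(1).
\]
By \eqref{far}, this is $O(L^{-1/2})+o(1)$. As $L$ is arbitrary, $v(t_n)\to v_\infty$ in $H^1$.
\end{proof}

Both theorems are trivial for $u=0$. Otherwise we rescale so that $m(\psi)=1$, and we may assume $\Lambda\geq1$. By Proposition~\ref{P:Q}, the hypothesis becomes
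\begin{equation}\label{level}
e(\psi)\leq\Lambda\,m(Q)e(Q)=12\Lambda+o(1)\qtq{as}h\to0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:all}]
Take $e_0=13\Lambda$. Suppose $\K(\psi(t_n))\to\infty$ with $t_n\to\infty$. Pass to a limit solution $\phi$ and choose a regular time $t_0<0$. Along a subsequence, $\psi(t_n+t_0)\rightharpoonup\phi(t_0)$ in $H^1$. By Proposition~\ref{P:strong}, $\phi$ is strong on $[t_0,0]$. Lemma~\ref{L:weak} then shows that $\psi(t_n)$ converges weakly in $H^1$ along this subsequence, a contradiction. This proves (i), and (ii) is Proposition~\ref{P:compact}.

Let $\mathcal Q$ be the set of sums of at most $\sqrt\Lambda$ ground states. If $h$ is small, then every limit solution satisfies $\operatorname{dist}_{L^2}(\phi(s),\mathcal Q)\leq\eps/2$ for all $s\in[0,1]$ outside a set of measure at most $\eps$. Otherwise, by \eqref{good}, this inequality would fail along a good sequence with $h_n\to0$. That contradicts Lemma~\ref{L:shells} and Proposition~\ref{P:Q}(i), because \eqref{level} gives $d^2\leq\Lambda$.

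Fix such an $h$. By (ii), every sequence $t_n\to\infty$ has a subsequence along which $v(t_n+t)\to\phi(t)$ in $H^1$ for all $t$, where $\phi$ is a limit solution. By Fatou's lemma,
\[
\limsup_{s_0\to\infty}\bigl|\{s\in[s_0,s_0+1]:\operatorname{dist}_{L^2}(v(s),\mathcal Q)>\eps\}\bigr|\leq\eps.
\]
This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Choose $e_0\in(12\Lambda,48)$ and suppose that $u$ is forward-global. For small $h$, \eqref{level} gives \eqref{normal}. By Theorem~\ref{T:all}, $v(t)=\psi(t)-e^{-itH}\psi_+$ has precompact range in $H^1$. Each of its limit points as $t\to\infty$ is a value of a limit solution. By Theorem~\ref{T:rigid}, each is therefore zero or a ground state.

Since $e^{itH}\psi(t)\rightharpoonup\psi_+$, conservation of mass gives $m(v(t))\to1-m(\psi_+)$. So all the limit points have the same mass. If this mass is zero, we obtain (ii). If it is positive, it determines the scale of the ground state, and we obtain (iii). The two cases exclude each other because linear waves tend weakly to zero.
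\end{proof}

\end{document}
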